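\documentclass{amsart}
\usepackage{amssymb, hyperref, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\dia}[1]{\langle #1 \rangle}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}

\begin{document}


\title{Morphisms from $X_0(p)$ and the classification of new modular curves}
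\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Derickx and Orli\'c that, for every prime $p$, the only morphism of degree greater than 1 from $X_0(p)$ to a curve of genus at least 2 is the Atkin--Lehner quotient. We also show that only finitely many new modular curves of genus at least 2 have composite level, which answers a question of Baker, Gonz\'alez-Jim\'enez, Gonz\'alez, and Poonen. In both cases, we use the action of the Hecke operator $T_2$ on an isogeny factor of the Jacobian to show that the morphism is the quotient by a Fuchsian group. For targets of genus 2, we rely instead on the known classification.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem of finding the curves of genus at least 2 that are dominated by a modular curve, which has been studied by Gonz\'alez-Jim\'enez--Gonz\'alez \cite{gg}, Baker--Gonz\'alez-Jim\'enez--Gonz\'alez--Poonen \cite{bggp}, and Derickx--Orli\'c \cite{do}. Our main result is the following statement, conjectured in \cite[Conjecture~1.5]{do}.

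\begin{theorem} \label{T:main}
Let $p$ be a prime, and let $X_0(p) \to Y$ be a morphism of degree greater than $1$, defined over $\CC$, to a curve of genus at least $2$. Then this morphism is isomorphic to the quotient map $X_0(p) \to X_0^+(p)$.
\end{theorem}

We fix some terminology before describing what was known. Curves are smooth, projective, and geometrically connected. Two morphisms out of a curve are \emph{isomorphic} if they differ by an isomorphism of the targets. Gonality is always measured over $\CC$. As in \cite{bggp}, we use the model of $X_1(N)$ over $\QQ$ whose function field consists of the functions with rational $q$-expansion. For $H$ a subgroup of $(\ZZ/p\ZZ)^\times/\{\pm 1\}$, we write $X_H(p)$ for the quotient of $X_1(p)$ by the corresponding diamond operators.

A nonconstant morphism $\pi\colon X_1(N) \to Y$ over $\QQ$ is \emph{new} if $\pi^* H^0(Y, \Omega)$ lies in the new subspace of $S_2(\Gamma_1(N))$. In that case $Y$ is a \emph{new modular curve of level $N$}. When $N$ is prime, every such morphism is new. We will use part (a) of the following statement and the genus 2 case of part (b).

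\begin{theorem} \label{T:known}
The following statements hold.
\begin{enumerate}
\item[(a)] \cite[Theorems~1.3 and~1.8]{bggp}
For each $B$, there are only finitely many new modular curves of genus at least $2$ and gonality at most $B$. In particular, there are only finitely many of each genus $g \geq 2$.
\item[(b)] \cite[Theorem~1.3 and Corollary~1.6]{do}
The conclusion of Theorem~\ref{T:main} holds for morphisms over $\QQ$ if $p < 3000$, or if $Y$ has genus $2$.
\end{enumerate}
\end{theorem}

Derickx and Orli\'c also treat the primes $p$ for which $J_0(p)$ is isogenous to a product of a simple factor in each Atkin--Lehner eigenspace and a factor of dimension at most 2 \cite[Theorem~1.4]{do}. We need no information on the dimensions of the simple factors. We obtain Theorem~\ref{T:main} from part (a) of the next result, which determines all new modular curves of genus at least 2 up to a finite set.

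\begin{theorem} \label{T:new}
The following statements hold.
\begin{enumerate}
\item[(a)]
For $p$ prime, every nonconstant morphism over $\QQ$ from $X_1(p)$ to a curve of genus at least $3$ is isomorphic to the quotient map onto $X_0^+(p)$ or onto some $X_H(p)$.
\item[(b)]
There are only finitely many new modular curves of composite level and genus at least $2$, all levels and all genera being counted together.
\end{enumerate}
\end{theorem}

By \cite[Theorem~1.10]{bggp}, there are only finitely many new modular curves of genus at least 2 with trivial character whose level is divisible by a given prime. Whether the condition on the character can be dropped is \cite[Question~1.11]{bggp}, and Theorem~\ref{T:new} shows that it can (Remark~\ref{R:question}). It also lowers the bound on the number of new modular curves of genus $g$ from $\exp((6+o(1))g^2)$ \cite[Remark~1.4]{bggp} to $O(g^{1/2} \log g)$ (Corollary~\ref{C:count}).

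Both parts rest on one statement about morphisms. Say that $\pi\colon X_1(N) \to Y$ is \emph{Fuchsian} if, over $\CC$, it is isomorphic to the projection $X_1(N) \to \Gamma \backslash \HH^*$ for some discrete subgroup $\Gamma$ of $\PSL_2(\RR)$ containing $\Gamma_1(N)$. Say that $\pi$ is \emph{optimal} if it is surjective on $H_1(\,\cdot\,, \ZZ)$, or equivalently if $\pi_*\colon J_1(N) \to J(Y)$ has connected kernel.

\begin{theorem} \label{T:fuchsian}
Let $\pi\colon X_1(N) \to Y$ be a nonconstant morphism over $\QQ$ to a curve of genus at least $3$. Assume either that $N$ is odd, or that $\pi$ is new and $Y$ is not hyperelliptic. If $\pi$ is optimal, or if $Y$ has gonality greater than $6$, then $\pi$ is Fuchsian.
\end{theorem}

To prove Theorem~\ref{T:fuchsian}, we consider the divisor $\pi_* T_2(x)$ on $Y$ attached to a point $x$ of $X_1(N)$. If this divisor and its analogue for the transpose of $T_2$ depend only on $\pi(x)$, then $\pi$ is Fuchsian (Lemma~\ref{L:criterion}). For $\pi$ optimal, the Hecke action on $J(Y)$ shows that the divisor \emph{class} depends only on $\pi(x)$ (Lemma~\ref{L:classes}). It remains to exclude the possibility that the divisor always moves in a pencil of degree 3. There are three cases.
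\begin{itemize}
\item
For $Y$ hyperelliptic, we use the monodromy of the three branches of $T_2$ (Lemma~\ref{L:hyperelliptic}).
\item
For $Y$ trigonal of genus at least 4, the pencil cannot vary with $x$, and it gives a modular function with an impossible symmetry (Lemma~\ref{L:trigonal}).
\item
For $Y$ a plane quartic, the pencil can vary. This forces $-T_2$ to come from an automorphism of $Y$, which we rule out at the cusp $\infty$ (Lemma~\ref{L:quartic}).
\end{itemize}

The use of gonality to turn a linear equivalence between Hecke divisors into an equality comes from the study of automorphisms of modular curves by Ogg \cite{ogg77}, Kenku--Momose \cite{km}, Baker--Hasegawa \cite{bh}, and Dose--Lido--Mercuri \cite{dlm, dlm2}. The use of the hyperbolic measure to recognize correspondences that commute with a Hecke correspondence is due to Clozel--Ullmo \cite{cu}; we give a direct proof in the case we need.

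We make no new computer calculations. The genus 2 case of Theorem~\ref{T:main} depends, through Theorem~\ref{T:known}(b), on those of \cite{gg, bggp, do}.

\section{Hecke operators and Fuchsian groups}
\label{sec:setup}

\begin{definition} \label{D:setup}
Unless otherwise stated, $X := X_1(N)$ and $\pi\colon X \to Y$ is a nonconstant morphism over $\QQ$, of degree $d$, to a curve of genus $g \geq 2$. Points, divisors, differentials, and automorphisms are taken over $\CC$. We identify a cusp form $f$ of weight 2 with the differential $f\,dq/q$, and put
\[
V := \pi^* H^0(Y, \Omega) \subseteq S_2(\Gamma_1(N)).
\]
Let $\phi\colon \HH \to Y$ be the composition of $\pi$ with the projection $z \mapsto [z]$ from the upper half-plane to $X$. Let $\Gamma$ be the group of $\gamma \in \PSL_2(\RR)$ with $\phi \circ \gamma = \phi$.

We view real matrices of positive determinant, and groups of them, inside $\PSL_2(\RR)$. For $\Lambda$ commensurable with $\PSL_2(\ZZ)$, put $X_\Lambda := \Lambda \backslash \HH^*$. Put $w_N := \smat{0}{-1}{N}{0}$ and $\Gamma_0^+(N) := \langle \Gamma_0(N), w_N \rangle$. For $M$ squarefree, let $\Gamma_0^*(M)$ be the group generated by $\Gamma_0(M)$ and all of its Atkin--Lehner involutions.
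\end{definition}

\begin{lemma} \label{L:stabilizer}
Let $F$ be a nonconstant $\Gamma_1(N)$-invariant holomorphic map from $\HH$ to a Riemann surface. Then the stabilizer of $F$ in $\PSL_2(\RR)$ is discrete and contains $\Gamma_1(N)$ with finite index. If $N$ is odd, it does not contain $z \mapsto z + \frac{1}{2}$.
\end{lemma}
\begin{proof}
Choose two points in an open disc on which $F$ is injective. An element of the stabilizer close to the identity fixes both points, and so is the identity. Hence the stabilizer is discrete, and the index is finite because $\Gamma_1(N)$ has finite covolume.

Each element of the stabilizer therefore has a power in $\Gamma_1(N)$, so its lifts to $\SL_2(\RR)$ have algebraic integers as eigenvalues. For $N$ odd, this excludes the matrix $\smat{1}{1/2}{0}{1} \smat{1}{0}{N}{1}$, whose trace is $2 + N/2$.
\end{proof}

In particular, $\pi$ factors through $X_\Gamma$, and it is Fuchsian if and only if $X_\Gamma \to Y$ has degree 1.

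\begin{remark} \label{R:field}
Let $C \to C'$ be a nonconstant morphism of complex curves, with $C'$ of genus at least 2, and let $\omega_1, \omega_2, \dots$ be a basis of $H^0(C', \Omega)$. The function field of $C'$ is generated by the functions $\omega_i/\omega_j$ and $d(\omega_1/\omega_2)/\omega_2$. Indeed, the ratios generate the function field of the canonical image, and if $C'$ is hyperelliptic then the last function is nonzero and odd under the hyperelliptic involution. Consequently, an automorphism of $C$ that preserves the pullback of $H^0(C', \Omega)$ descends to $C'$. This is \cite[Proposition~2.11]{bggp}.
\end{remark}

\begin{definition} \label{D:hecke}
Let $T$ be the Hecke correspondence $T_2$ on $X$, given by the double coset
\[
\Gamma_1(N) \smat{1}{0}{0}{2} \Gamma_1(N) = \bigsqcup_{i=0}^{k-1} \Gamma_1(N) \beta_i,
\qquad T([z]) = \sum_{i=0}^{k-1} [\beta_i z].
\]
Here $k=2$ for $N$ even and $k=3$ for $N$ odd. We take $\beta_0 z = z/2$ and $\beta_1 z = (z+1)/2$; for $N$ odd, $[\beta_2 z] = \dia{2}[2z]$. The transpose $T^t$ also has degree $k$, and acts on cusp forms as the Petersson adjoint of $T$. For $N$ odd, we have \cite[\S 5.2, \S 5.5]{ds}
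\begin{equation} \label{eq:hecke}
T^t = \dia{2}^{-1} T, \qquad a_n(Tf) = a_{2n}(f) + 2 a_{n/2}(\dia{2} f),
\end{equation}
where $a_{n/2} := 0$ for $n$ odd.
\end{definition}

\begin{lemma} \label{L:stable}
The space $V$ is stable under the diamond operators. Moreover:
\begin{enumerate}
\item[(a)] if $N$ is odd, then $V$ is stable under $T$ and $T^t$;
\item[(b)] if $\pi$ is new, then $V$ is spanned by a Galois-stable set of newforms, $V$ is stable under $T$, $T^t$, and $w_N$, and $\Gamma_0^+(N)$ normalizes $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
By results of Shimura and Ribet, recalled in \cite[\S 3.1]{bggp}, there is an isogeny $J_1(N) \sim \prod_f A_f^{n_f}$ over $\QQ$, indexed by the Galois orbits of newforms of level dividing $N$. The $A_f$ are $\QQ$-simple and pairwise nonisogenous, and $\End_\QQ(A_f) \otimes \QQ$ is the coefficient field $E_f$. Thus
\[
\End_\QQ(J_1(N)) \otimes \QQ = \prod_f M_{n_f}(E_f).
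\]
The diamond operators act on each factor by a scalar in $E_f$, as does $T$ when $N$ is odd. These operators therefore commute with the endomorphism $\pi^* \pi_*$, whose image on cusp forms is $V$. With \eqref{eq:hecke}, this proves the first assertion and (a).

For $f$ of level exactly $N$ we have $n_f = 1$. Hence if $\pi$ is new, $V$ is spanned by a union of Galois orbits of newforms. Newforms are eigenvectors for $T$ and $T^t$, and $w_N$ carries a newform to a multiple of its complex conjugate, so $V$ is stable under these operators. By Remark~\ref{R:field}, each $\gamma \in \Gamma_0^+(N)$ satisfies $\phi \circ \gamma = a \circ \phi$ for some $a \in \Aut(Y)$. The maps $\phi \circ \gamma$ and $\phi$ then have the same stabilizer, so $\gamma$ normalizes $\Gamma$.
\end{proof}

For $N$ odd, we write $\delta$ for the automorphism of $Y$ induced by $\dia{2}$, which exists by Lemma~\ref{L:stable} and Remark~\ref{R:field}.

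The last lemma of this section is a variant of the standard description of the maximal discrete groups commensurable with $\PSL_2(\ZZ)$.

\begin{lemma} \label{L:tree}
Suppose that $\gcd(N,6) = 1$. Write $N = ML^2$ with $M$ squarefree, and put $\alpha := \smat{L}{0}{0}{1}$. Then every discrete subgroup $\Lambda$ of $\PSL_2(\RR)$ containing $\Gamma_0^+(N)$ is contained in $\alpha^{-1} \Gamma_0^*(M) \alpha$.
\end{lemma}
\begin{proof}
The group $\Lambda$ contains $\Gamma_0(N)$ with finite index, so it lies in the commensurator $\PGL_2^+(\QQ)$. For each prime $\ell$, it has a finite orbit on the Bruhat--Tits tree of $\PGL_2(\QQ_\ell)$, and hence fixes a point of the geometric realization of the tree.

Let $\ell^n$ be the exact power of $\ell$ dividing $N$, and let $v_j$ be the vertex given by the lattice $\ZZ_\ell \oplus \ell^j \ZZ_\ell$. We claim that the fixed set of $\Gamma_0(N)$ is the segment $[v_0, v_n]$. The closure of $\Gamma_0(N)$ in $\SL_2(\ZZ_\ell)$ consists of the matrices that are upper triangular modulo $\ell^n$. For $n=0$, this group permutes the neighbors of $v_0$ transitively, which proves the claim. For $n>0$ we have $\ell \geq 5$, so the only neighbors of $v_j$ fixed by the diagonal subgroup are $v_{j \pm 1}$. The fixed set of the diagonal subgroup is therefore the line through the $v_j$, and the two unipotent subgroups impose $0 \leq j \leq n$.

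Since $w_N$ reverses this segment, the point fixed by $\Lambda$ is its midpoint. The matrix $\alpha$ carries the midpoint to $v_0$ if $\ell \nmid M$, and to the midpoint of $[v_0, v_1]$ if $\ell \mid M$. Hence $\alpha \Lambda \alpha^{-1}$ normalizes the standard Eichler order of level $M$, whose normalizer in $\PGL_2^+(\QQ)$ is $\Gamma_0^*(M)$.
\end{proof}

\section{Descent of correspondences}
\label{sec:descent}

\begin{definition}
For $S \in \{T, T^t\}$, we say that $S$ \emph{descends} if the divisors $\pi_* S(x)$ and $\pi_* S(x')$ are equal for all but finitely many pairs $(x,x') \in X \times X$ with $\pi(x) = \pi(x')$.
\end{definition}

The proof of the following criterion follows the strategy of \cite{cu}.

\begin{lemma} \label{L:criterion}
If both $T$ and $T^t$ descend, then $\pi$ is Fuchsian.
\end{lemma}
\begin{proof}
Let $R$ be the symmetric correspondence $x \mapsto \pi^*(\pi(x))$ on $X$. Evaluating at a general point, the hypothesis gives $RTR = d\,RT$ and $RT^tR = d\,RT^t$. The transpose of the second identity is $RTR = d\,TR$, so
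\begin{equation} \label{eq:commute}
RT = TR.
\end{equation}

Let $\mu$ be the hyperbolic area form on $\HH$, and also the induced form on the complement in $X$ of the cusps and elliptic points. Outside a finite subset of $X$, define a continuous positive function $\rho$ by
\[
\rho \mu = \pi^* \pi_* \mu = \sum_h h^* \mu,
\]
where $h$ runs over the $d$ local branches of $R$. We have $\int_X \rho\mu = d \int_X \mu < \infty$. The local branches of $T$ preserve $\mu$. Thus, summing the pullbacks of $\mu$ along all branches of each side of \eqref{eq:commute}, we obtain
\[
\sum_{y \in T(x)} \rho(y) = k \rho(x)
\]
for general $x$. By the strict concavity of the square root,
\[
\frac{1}{k} \sum_{y \in T(x)} \rho(y)^{1/2} \leq \rho(x)^{1/2},
\]
with equality only if $\rho(y) = \rho(x)$ for all $y \in T(x)$. The two sides have the same finite integral against $\mu$, because $T^t$ has degree $k$. Hence equality holds almost everywhere.

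Now view $\rho$ as a locally integrable function on $\HH$. Its stabilizer in $\PSL_2(\RR)$ is closed and contains both $\Gamma_1(N)$ and $z \mapsto z/2$. It therefore contains $\smat{1}{2^j}{0}{1}$ and $\smat{1}{0}{2^j N}{1}$ for all $j \in \ZZ$, hence both unipotent subgroups, hence all of $\PSL_2(\RR)$. So $\rho$ is constant. This means that $\mu$ is the pullback along $\phi$ of a form defined outside a finite subset of $Y$.

Let $z, z' \in \HH$ lie over the same general point of $Y$. There is a local biholomorphism $h$ with $h(z) = z'$ and $\phi \circ h = \phi$, and we have just shown that $h^*\mu = \mu$. Being conformal and area-preserving, $h$ is a local isometry, and so extends to some $\gamma \in \PSL_2(\RR)$. By analytic continuation $\gamma \in \Gamma$. Thus $\Gamma$ is transitive on a general fiber of $\phi$, and $X_\Gamma \to Y$ has degree 1.
\end{proof}

\begin{lemma} \label{L:classes}
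Let $S \in \{T, T^t\}$, suppose that $V$ is stable under $S$, and put $c(x) := \pi_* S(x)$.
\begin{enumerate}
\item[(a)] If $Y$ has gonality greater than $6$, then $S$ descends.
\item[(b)] If $\pi$ is optimal, then $\pi_* S = t \pi_*$ on $J(X)$ for some $t \in \End(J(Y))$. In this case, either $S$ descends or $h^0(c(x)) \geq 2$ for all $x \in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The tangent space of $\ker(\pi_*) \subseteq J(X)$ is the annihilator of $V$. The homomorphism $\pi_* S\colon J(X) \to J(Y)$ pulls back differentials into $SV \subseteq V$, so it kills the identity component of $\ker(\pi_*)$.

For (a), let $Z$ be an irreducible component of $X \times_Y X$; it is a curve, finite over both factors. For $(x,x') \in Z$, the class of $x - x'$ lies in $\ker(\pi_*)$. The class of $c(x) - c(x')$ thus takes finitely many values on $Z$, and so is constant. Fixing $(x_0, x_0') \in Z$, we get
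\[
c(x) + c(x_0') \sim c(x') + c(x_0) \qquad ((x,x') \in Z).
\]
Both sides are effective of degree $2k \leq 6$, so they are equal. For all but finitely many $(x,x') \in Z$, neither $c(x)$ nor $c(x')$ meets $c(x_0) + c(x_0')$, and then $c(x) = c(x')$.

For (b), the kernel of $\pi_*$ is connected, which gives $t$. Hence $c(x) \sim c(x')$ whenever $\pi(x) = \pi(x')$, and the two divisors are equal if $h^0(c(x)) = 1$. By semicontinuity, the set of $x$ with $h^0(c(x)) \geq 2$ is either finite or all of $X$.
\end{proof}

\section{Pencils of degree 3}
\label{sec:pencils}

In the three lemmas of this section, we assume that $N$ is odd, $\pi$ is optimal, and $g \geq 3$. Put $c(x) := \pi_* T(x)$ and $\phi_i := \phi \circ \beta_i$, so that
\[
c([z]) = \phi_0(z) + \phi_1(z) + \phi_2(z) = \phi\left(\frac{z}{2}\right) + \phi\left(\frac{z+1}{2}\right) + \delta \phi(2z).
\]
We say that $c$ \emph{moves} if $h^0(c(x)) \geq 2$ for all $x \in X$. We show that this never happens.

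\begin{lemma} \label{L:hyperelliptic}
If $Y$ is hyperelliptic, then $c$ does not move.
\end{lemma}
\begin{proof}
Suppose that it does, and let $\iota$ be the hyperelliptic involution. Since $g \geq 3$, a divisor of degree 3 with $h^0 \geq 2$ is special. Its linear system is therefore the hyperelliptic pencil plus a base point. Hence for every $z \in \HH$ there are indices $i \neq j$ with $\phi_i(z) = \iota \phi_j(z)$. Each of these three equations holds either identically or on a discrete set, so one of them holds identically.

By Definition~\ref{D:hecke}, composition with elements of $\Gamma_1(N)$ permutes $\phi_0, \phi_1, \phi_2$ transitively. It therefore also permutes the three unordered pairs transitively, and all three equations hold identically. Then $\phi_0 = \iota \phi_1 = \phi_2 = \iota \phi_0$, which is impossible because $\phi_0$ is nonconstant.
\end{proof}

\begin{lemma} \label{L:trigonal}
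Suppose that $Y$ is not hyperelliptic and that $c$ moves. Then the class of $c(x)$ is not constant, and $g = 3$.
\end{lemma}
\begin{proof}
Suppose that the divisors $c(x)$ all lie in one complete linear system. As $Y$ has no pencil of degree at most 2, this system is a pencil without base points. The divisors $c(x)$ are thus fibers of a single morphism $v\colon Y \to \PP^1$. In particular $v \circ \phi_0 = v \circ \phi_1$. This says that $v \circ \phi$ is invariant under $z \mapsto z + \frac{1}{2}$, contradicting Lemma~\ref{L:stabilizer}.

By Martens's theorem \cite[Theorem~IV.5.1]{acgh}, a nonhyperelliptic curve of genus at least 4 has only finitely many divisor classes of degree 3 with $h^0 \geq 2$. Since $X$ is connected, $g \geq 4$ would force the class of $c(x)$ to be constant.
\end{proof}

\begin{lemma} \label{L:quartic}
If $Y$ is a nonhyperelliptic curve of genus $3$, then $c$ does not move.
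\end{lemma}
\begin{proof}
Suppose that it does, and let $K$ be a canonical divisor on $Y$. By Riemann--Roch, $K - c(x)$ is linearly equivalent to a point for every $x$. By Lemma~\ref{L:classes}(b), the morphism $X \to \Pic^1(Y)$ given by $x \mapsto K - c(x)$ factors through $\pi$. Since $Y$ embeds in $\Pic^1(Y)$, we obtain a morphism $\sigma\colon Y \to Y$ with
\begin{equation} \label{eq:collinear}
K \sim c(x) + \sigma(\pi(x)) \qquad (x \in X).
\end{equation}
It is nonconstant by Lemma~\ref{L:trigonal}, and so is an automorphism. Pulling back translation-invariant differentials along \eqref{eq:collinear} gives
\begin{equation} \label{eq:T is sigma}
T \pi^* \omega = - \pi^* \sigma^* \omega \qquad (\omega \in H^0(Y, \Omega)).
\end{equation}

We first compute $\sigma^2$. The automorphism $\sigma$ preserves the norm $i\int_Y \omega \wedge \overline{\omega}$, which is proportional to the Petersson norm of $\pi^*\omega$. By \eqref{eq:T is sigma}, $T$ is therefore unitary on $V$, that is, $T^t T = 1$ on $V$. By \eqref{eq:hecke}, this says that $T^2 = \dia{2}$ on $V$. Hence $\sigma^2$ and $\delta$ have the same action on $H^0(Y, \Omega)$. As the canonical map of $Y$ is an embedding, $\sigma^2 = \delta$.

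We next show that $\sigma$ fixes $P := \pi(\infty)$. We have $c(\infty) = 2P + \delta P$. Taking $x = \infty$ in \eqref{eq:collinear} and then applying $\sigma$, we get
\[
2P + \sigma P + \sigma^2 P \sim K \sim 2\sigma P + \sigma^2 P + \sigma^3 P.
\]
Thus $2P \sim \sigma P + \sigma^3 P$. Since $Y$ is not hyperelliptic, these divisors are equal, so $\sigma P = P$. It follows that $\delta P = P$ as well.

Finally, choose $\omega \in H^0(Y, \Omega)$ with a simple zero at $P$; it corresponds to a line through $P$ that is not tangent there to the plane quartic $Y$. Then $\sigma^* \omega$ and $\delta^* \omega$ also have simple zeros at $P$. Let $e$ be the ramification index of $\pi$ at $\infty$, and write $\pi^*\omega = f\,dq/q$. The power series $f$ and $\dia{2} f$ have order exactly $2e$, and by \eqref{eq:T is sigma} so does $Tf$. But \eqref{eq:hecke} gives $a_e(Tf) = a_{2e}(f) \neq 0$, a contradiction.
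\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fuchsian}]
By Lemma~\ref{L:stable}, $V$ is stable under $T$ and $T^t$. By Lemma~\ref{L:criterion}, it suffices to show that both descend.
\begin{itemize}
\item
If $Y$ has gonality greater than 6, this is Lemma~\ref{L:classes}(a).
\item
If $\pi$ is optimal and $N$ is even, then $Y$ is not hyperelliptic and the divisors $\pi_* T(x)$, $\pi_* T^t(x)$ have degree 2. They therefore have $h^0 = 1$, and Lemma~\ref{L:classes}(b) applies.
\item
If $\pi$ is optimal and $N$ is odd, then $c$ does not move by Lemmas~\ref{L:hyperelliptic}, \ref{L:trigonal}, and~\ref{L:quartic}. So $T$ descends by Lemma~\ref{L:classes}(b). So does $T^t$, because $\pi_* T^t(x) = \delta^{-1} c(x)$ by \eqref{eq:hecke}.
\qedhere
\end{itemize}
\end{proof}

\section{Prime level}
\label{sec:prime}

For $N = p$ prime, we first list the Fuchsian morphisms and then remove the hypothesis of optimality. Since $g \geq 2$, we have $p \geq 13$.

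\begin{lemma} \label{L:prime fuchsian}
If $N = p$ and $\pi$ is Fuchsian, then $\pi$ is isomorphic to the quotient map onto $X_0^+(p)$ or onto some $X_H(p)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:stable}(b), $\Gamma \cdot \Gamma_0^+(p)$ is a group containing $\Gamma$ with finite index, so it is discrete. By Lemma~\ref{L:tree}, $\Gamma \subseteq \Gamma_0^+(p)$. Hence $\pi$ is the quotient by a subgroup $W$ of the dihedral group $D := \Gamma_0^+(p)/\Gamma_1(p)$ of order $p-1$. If $W$ consists of diamond operators, we obtain some $X_H(p)$.

Suppose not. The group $D$ acts simply transitively on the $p-1$ cusps of $X_1(p)$. The elements that are not diamond operators carry $\infty$ to the $(p-1)/2$ cusps above $0 \in X_0(p)$. In our model, $\infty$ is rational while the cusps above $0$ form one Galois orbit. The fiber of $\pi$ through $\infty$ is Galois-stable and contains one cusp above $0$, so it contains them all. Thus $W$ contains every element of $D$ that is not a diamond operator, and so $W = D$.
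\end{proof}

\begin{remark} \label{R:automorphisms}
We will use the following known facts.
\begin{enumerate}
\item[(a)]
For $p \geq 23$, the curve $X_0(p)$ has genus at least 2. Its automorphism group over $\CC$ is $\{1, w_p\}$, except for $p = 37$ when it has order 4 \cite{ogg77, km}.
\item[(b)]
If $X_0^+(p)$ has genus at least 3, then its automorphism group over $\CC$ is trivial \cite{bh}.
\item[(c)]
The abelian variety $J_0(p)$ has purely toric reduction at $p$, whereas the quotient of $J_1(p)$ by the image of $J_0(p)$ has potentially good reduction at $p$ \cite{dr}.
\item[(d)]
Let $n$ be the degree of $X_H(p) \to X_0(p)$. Then $X_H(p)$ has $2n$ cusps, $2n\epsilon_2$ elliptic points of order 2, and $2n\epsilon_3$ elliptic points of order 3. Here $\epsilon_r = 1$ if $r$ divides $\#H$, and $\epsilon_r = 0$ otherwise. Its genus $g_H$ therefore satisfies
\begin{equation} \label{eq:genus}
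12(g_H - 1) = n(p - 11 - 6\epsilon_2 - 8\epsilon_3).
\end{equation}
\end{enumerate}
\end{remark}

\begin{lemma} \label{L:etale}
Suppose that $N = p$ and that $\pi$ factors as $X \to Y' \to Y$. Assume that the first map is the quotient map onto $X_0^+(p)$ or some $X_H(p)$, and that over $\CC$ the second is \'etale and Galois with group $G$. Then $\pi$ is Fuchsian.
\end{lemma}
\begin{proof}
We may assume that $G \neq 1$. The genus $g'$ of $Y'$ satisfies $g' - 1 = \#G \cdot (g-1)$, so $g' \geq 3$. By Remark~\ref{R:automorphisms}(b), $Y' = X_H(p)$ for some $H$, and by \eqref{eq:genus}, $p \geq 17$.

Suppose that $p \in \{17, 19\}$. By \eqref{eq:genus}, $X_H(p)$ has genus 1 for $H \neq 1$, while $X_1(17)$ has genus 5 and $X_1(19)$ has genus 7. Hence there is one newform with trivial character, and the characters of the others have order 8 for $p = 17$ and order 9 for $p=19$. The Galois orbits of newforms thus have sizes $1,4$ for $p=17$ and $1,6$ for $p = 19$. By Lemma~\ref{L:stable}(b), $g$ is a sum of orbit sizes. This is incompatible with $2 \leq g \leq (g'+1)/2$.

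Suppose now that $p \geq 23$. Let $A$ be the image of $J_0(p)$ in $J(Y')$. By Remark~\ref{R:automorphisms}(c), there is no nonzero homomorphism $A \to J(Y')/A$ over $\CC$, so every automorphism of $Y'$ preserves $A$. It therefore preserves the pullback of $H^0(X_0(p), \Omega)$, and descends to $X_0(p)$ by Remark~\ref{R:field}.

We claim that the resulting homomorphism $G \to \Aut(X_0(p))$ has image in $\{1, w_p\}$. For $p \neq 37$, this is Remark~\ref{R:automorphisms}(a). For $p = 37$, \eqref{eq:genus} gives $g' = 2, 4, 4, 10, 16, 40$ for $n = 1,2,3,6,9,18$ respectively. Since $\#G$ divides $g'-1$, it is odd, and so the image is trivial.

The cover $X_H(p) \to X_0^+(p)$ is Galois, and by the claim $G$ is contained in its Galois group. Hence $G$ is induced by elements of $\Gamma_0^+(p)$, and $\pi$ is Fuchsian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:new}(a)]
Put $Y_0 := Y$. Given $Y_i$, let $Y_{i+1}$ be the curve whose function field is the maximal unramified abelian extension of $\CC(Y_i)$ inside $\CC(X)$. By induction, these fields are stable under $\Aut(\CC/\QQ)$, so the morphisms $X \to Y_i$ are defined over $\QQ$.

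The Galois group of $Y_{i+1} \to Y_i$ is the cokernel of $H_1(X, \ZZ) \to H_1(Y_i, \ZZ)$. As the degrees are bounded, $X \to Y_r$ is optimal for some $r$. This morphism is Fuchsian by Theorem~\ref{T:fuchsian}. If $X \to Y_{i+1}$ is Fuchsian, then so is $X \to Y_i$, by Lemma~\ref{L:prime fuchsian} and Lemma~\ref{L:etale}. Hence $\pi$ is Fuchsian, and we conclude by Lemma~\ref{L:prime fuchsian}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\psi\colon X_0(p) \to Y$ be the given morphism. We first descend it to $\QQ$. All endomorphisms of a semistable abelian variety over $\QQ$ are defined over $\QQ$ \cite{ribet}. This applies to the endomorphism $\psi^* \psi_*$ of $J_0(p)$, so $\psi^* H^0(Y, \Omega)$ has a basis defined over $\QQ$. By Remark~\ref{R:field}, the field $\psi^* \CC(Y)$ is generated over $\CC$ by functions defined over $\QQ$. We may therefore assume that $Y$ and $\psi$ are defined over $\QQ$.

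If $Y$ has genus 2, we apply Theorem~\ref{T:known}(b). Otherwise, we apply Theorem~\ref{T:new}(a) to the composition $X_1(p) \to X_0(p) \to Y$. Among the quotients listed there, only $X_0(p)$ and $X_0^+(p)$ lie below $X_0(p)$, and the former is excluded because $\deg \psi > 1$.
\end{proof}

\section{Composite level}
\label{sec:composite}

For $N$ composite, we use the absence of oldforms from $V$ to bound the gonality of the quotient of $Y$ by the diamond operators.

\begin{lemma} \label{L:gonality}
Suppose that $N$ is composite and that $\pi$ is new and Fuchsian. Put $\Lambda := \Gamma \cdot \Gamma_0(N)$. Then $X_\Lambda$ has gonality at most $72$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:stable}(b), both $\Lambda$ and $\Lambda^+ := \Gamma \cdot \Gamma_0^+(N)$ are discrete groups, and $[\Lambda^+ : \Lambda] \leq 2$. We have
\begin{equation} \label{eq:all new}
S_2(\Lambda^+) \subseteq S_2(\Lambda) \subseteq S_2(\Gamma) = V,
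\end{equation}
so these spaces are orthogonal to the oldforms of level $N$.

We first treat the case where $N$ has a prime factor $\ell \leq 71$ (compare \cite[Theorem~1.10]{bggp}). Consider the projections $\psi\colon X_0(N) \to X_\Lambda$ and $b\colon X_0(N) \to X_0(N/\ell)$. By \eqref{eq:all new}, $b_* \psi^*$ vanishes on holomorphic differentials, so $\psi_* b^*\colon J_0(N/\ell) \to J(X_\Lambda)$ is zero. The effective divisors $\psi_* b^*(x)$, for $x \in X_0(N/\ell)$, are thus all linearly equivalent. They cover $X_\Lambda$ and have degree at most $\ell + 1 \leq 72$, which gives the bound.

From now on, assume that all prime factors $\ell$ of $N$ exceed 71. For such $\ell$, the curve $X_0^+(\ell)$ has positive genus \cite{ogg75}, so we may choose a nonzero form $f_\ell \in S_2(\Gamma_0^+(\ell))$. As $N$ is composite, $f_\ell(mz)$ is an oldform of level $N$ whenever $m$ divides $N/\ell$. With notation as in Lemma~\ref{L:tree}, we have
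\[
\Delta := \alpha \Lambda^+ \alpha^{-1} \subseteq \Gamma_0^*(M),
\]
and $h(Lz) \in V$ for every $h \in S_2(\Delta)$. We distinguish three cases.
\begin{itemize}
\item
Suppose that $M$ has a prime factor $\ell$. Summing the images of $f_\ell$ under the Atkin--Lehner involutions of level $M$ indexed by the divisors of $M/\ell$, we obtain
\[
h(z) := \sum_{m \mid M/\ell} m f_\ell(mz) \in S_2(\Gamma_0^*(M)) \subseteq S_2(\Delta).
\]
This form has the same leading term as $f_\ell$, so it is nonzero. But $h(Lz)$ is an oldform of level $N$, contradicting \eqref{eq:all new}.

\item
Suppose that $M = 1$, so that $N = L^2$ and $\Delta \subseteq \PSL_2(\ZZ)$. The preimage $\widetilde{\Delta}$ of $\Delta$ in $\SL_2(\ZZ)$ contains $\smat{0}{-1}{1}{0}$ and all matrices that are diagonal modulo $L$. Suppose that for some prime $\ell \mid L$, the group $\widetilde{\Delta}$ does not surject onto $\SL_2(\FF_\ell)$. Its image contains the normalizer of the diagonal torus, which is a maximal subgroup for $\ell \geq 13$ by Dickson's classification. The image thus equals this normalizer, which means that
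\[
\Delta \subseteq \smat{\ell}{0}{0}{1} \Gamma_0^+(\ell^2) \smat{\ell}{0}{0}{1}^{-1}.
\]
The sum of $f_\ell$ and its image under $w_{\ell^2}$ is the nonzero form $f_\ell(z) + \ell f_\ell(\ell z) \in S_2(\Gamma_0^+(\ell^2))$. Hence $V$ contains the nonzero oldform $f_\ell(Lz/\ell) + \ell f_\ell(Lz)$, again a contradiction.

\item
In the remaining case, $M = 1$ and $\widetilde{\Delta}$ surjects onto $\SL_2(\FF_\ell)$ for every prime $\ell \mid L$. For $\ell \geq 5$, no proper subgroup of $\SL_2(\ZZ/\ell^n\ZZ)$ surjects onto $\SL_2(\FF_\ell)$ \cite[IV.3.4, Lemma~3]{serre}. It follows that the only simple quotient of $\SL_2(\ZZ/\ell^n\ZZ)$ is $\PSL_2(\FF_\ell)$, and then by Goursat's lemma that $\widetilde{\Delta}$ surjects onto $\SL_2(\ZZ/L\ZZ)$. Since $\widetilde{\Delta}$ contains $\Gamma(L)$, we get $\Delta = \PSL_2(\ZZ)$. So $X_{\Lambda^+}$ has genus 0, and $X_\Lambda$ has gonality at most 2.
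\qedhere
\end{itemize}
\end{proof}

To pass from $X_\Lambda$ back to $Y$, we bound abelian covers by congruence curves. By a \emph{congruence group} we mean a discrete subgroup of $\PSL_2(\RR)$ containing some $\Gamma(n)$.

\begin{lemma} \label{L:abelian}
For each $B$, there exists $B'$ with the following property. If $\Lambda' \subseteq \Lambda$ are congruence groups, $\Lambda'$ contains the commutator subgroup of $\Lambda$, and $X_\Lambda$ has genus at most $B$, then $X_{\Lambda'}$ has genus at most $B'$.
\end{lemma}
\begin{proof}
By a theorem of Thompson \cite{thompson} (see also \cite{cummins}), the congruence groups of any given genus fall into finitely many conjugacy classes. An element conjugating one congruence group to another lies in the commensurator $\PGL_2^+(\QQ)$, and so preserves the class of congruence groups. We may therefore assume that $\Lambda \supseteq \Gamma(n)$, with $n$ depending only on $B$.

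The closure of $\Gamma(n)$ in $\SL_2(\widehat{\ZZ})$ is a product of open subgroups $K_\ell \subseteq \SL_2(\ZZ_\ell)$. The closed commutator subgroup of $K_\ell$ is open, because the Lie algebra $\mathfrak{sl}_2$ is perfect. It equals $\SL_2(\ZZ_\ell)$ for $\ell \nmid 6n$, by the lemma of Serre quoted above. Hence the closure of the commutator subgroup of $\Gamma(n)$ contains $\Gamma(n')$ for some $n'$ depending only on $n$. The preimage of $\Lambda'$ in $\SL_2(\ZZ)$ is closed in the congruence topology, so it contains $\Gamma(n')$. We may take $B'$ to be the genus of $X_{\Gamma(n')}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:new}(b)]
Let $\pi$ be new of composite level. By Theorem~\ref{T:known}(a), we may assume that $Y$ has gonality greater than 6. Then $\pi$ is Fuchsian by Theorem~\ref{T:fuchsian}.

Define $\Lambda$ as in Lemma~\ref{L:gonality}. The curve $X_\Lambda$ is the quotient of $Y$ by the diamond operators, so the morphism $X \to X_\Lambda$ is defined over $\QQ$ and is new. By Lemma~\ref{L:gonality} and Theorem~\ref{T:known}(a), the genus of $X_\Lambda$ is bounded by an absolute constant. The group $\Lambda/\Gamma$ is a quotient of $\Gamma_0(N)/\Gamma_1(N)$, and so is abelian. By Lemma~\ref{L:abelian}, the genus of $Y = X_\Gamma$ is also bounded by an absolute constant. One more application of Theorem~\ref{T:known}(a) completes the proof.
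\end{proof}

\begin{corollary} \label{C:count}
The number of new modular curves of genus $g \geq 2$ is $O(g^{1/2} \log g)$.
\end{corollary}
\begin{proof}
By Theorem~\ref{T:known}(a) and Theorem~\ref{T:new}, it suffices to count the curves $X_H(p)$ and $X_0^+(p)$ of genus $g$. By \eqref{eq:genus}, there are at most four curves $X_H(p)$ for each divisor $n$ of $12(g-1)$, hence $O(g^{1/2})$ in all. The number of fixed points of $w_p$ on $X_0(p)$ is a sum of class numbers of imaginary quadratic orders of discriminants $-p$ and $-4p$, and so is $O(p^{1/2} \log p)$. Thus $X_0^+(p)$ has genus $p/24 + O(p^{1/2} \log p)$. If this genus equals $g$, then $p = 24g + O(g^{1/2} \log g)$.
\end{proof}

\begin{remark} \label{R:question}
Given a prime $p$, a new modular curve of genus at least 2 and level divisible by $p$ either has level $p$ or belongs to the finite set of Theorem~\ref{T:new}(b), which does not depend on $p$. The curves of level $p$ form a finite computable set, by the algorithmic de Franchis--Severi theorem of \cite{bggp}. So \cite[Question~1.11]{bggp} has an affirmative answer. We have not attempted to list the curves of composite level.
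\end{remark}

\begin{remark}
The arguments of \S\ref{sec:pencils} do not extend to $g=2$, where every divisor of degree 3 moves in a pencil. Morphisms of odd level that are not Fuchsian do occur in that genus. Bars and Gonz\'alez \cite{bg} show that $X_0^*(645)$ has an involution whose quotient has genus 2. The resulting morphism from $X_1(645)$ is not Fuchsian, because $\Gamma_0^*(645)$ is a maximal discrete group.
\end{remark}

\end{document}
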